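# Calabi–Yau Manifolds with Involutions and Chains of Elliptic Curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a Calabi–Yau manifold of any dimension $n$ with an involution whose fixed locus is a non-empty divisor. We prove that $X$ is an Oka manifold, and in particular that it is dominated by $\mathbf C^n$. This follows from a general theorem: a smooth quasi-projective variety is Oka as soon as two very general points can be joined by a chain of images of $\mathbf C^*$ and of elliptic curves. Nothing is assumed about the deformations of these curves.

## Introduction

Let $X$ be a Calabi–Yau manifold of dimension $n\ge2$, that is, a simply connected complex projective manifold carrying a Kähler metric of holonomy $SU(n)$. Let $\sigma$ be an involution of $X$ whose fixed locus is a non-empty divisor. For $n=2$ these are the pairs which Zhang [Z] constructed from log del Pezzo surfaces and rational elliptic surfaces. In higher dimension there is no such list. We shall nevertheless use the quotient $X/\sigma$ to show that $X$ is as far from hyperbolic as possible.

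A connected complex manifold $X$ of dimension $n$ is *Oka* if every holomorphic map to $X$ from a neighbourhood of a compact convex set $K\subset\mathbf C^m$ is a uniform limit on $K$ of holomorphic maps $\mathbf C^m\to X$. This is equivalent to the Oka principle, with approximation and interpolation, for maps from Stein manifolds to $X$ [F]. The manifold is *strongly dominable* if for every $x\in X$ there is a holomorphic map $f:\mathbf C^n\to X$ with $f(0)=x$ and $df_0$ invertible.

Our results are Theorems 1, 3 and 4 and Corollary 5.

**Theorem 1.** *Let $X$ be a Calabi–Yau manifold with an involution whose fixed locus is a non-empty divisor. Then every smooth projective variety birational to $X$ is strongly dominable and Oka.*

**Remark 2.** (1) Buzzard and Lu [BL] proved that elliptic and Kummer K3 surfaces are dominated by $\mathbf C^2$. Xie and Zhao [XZ] found the first Oka K3 surfaces, and [OA] shows that all K3 surfaces are Oka. So the interest of Theorem 1 lies in dimension $n\ge3$.

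(2) An, Du, Guo, Wang and Xie [ADGWX1] proved that rationally connected projective manifolds are Oka. They also proved that *every strongly dominable manifold is Oka* [ADGWX1, Theorem 1.4]. We use this to pass from strong dominability to the Oka property. Our proof of strong dominability depends on no preprint. For torus fibrations see [ADGWX2].

(3) Theorem 1 has no genericity assumption, and $X$ need not have a fibration. We do not treat involutions whose fixed locus also has components of higher codimension.

A *non-hyperbolic curve* in a complex variety is the image of a non-constant morphism from $\mathbf C^*$ or from an elliptic curve. Images of $\mathbf A^1$ and $\mathbf P^1$ are included, since $\mathbf C^*$ maps onto both. We call an irreducible variety *chain connected* if two very general points lie on a connected finite union of non-hyperbolic curves. The main result of the paper is the following.

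**Theorem 3.** *Let $X$ be a smooth chain connected quasi-projective variety. Then:*

(1) *Every holomorphic map to $X$ from a neighbourhood of a product $Q\subset\mathbf C^m$ of closed rectangles is a uniform limit on $Q$ of holomorphic maps $\mathbf C^m\to X$. In particular $X$ is strongly dominable.*

(2) *$X$ is Oka.*

The link with involutions is given by the next theorem.

**Theorem 4.** *Let $Y$ be a smooth rationally connected projective variety. Let $X\to Y$ be a normal irreducible double covering with branch divisor $B$, and suppose that $-(2K_Y+B)$ is nef. Then:*

(1) *$X$ is chain connected.*

(2) *If $X$ has klt singularities, then every projective resolution of $X$ is chain connected, and hence Oka.*

**Corollary 5.** *The following smooth projective varieties are chain connected and Oka.*

(1) *Resolutions of klt double coverings of a Fano manifold $Y$ branched along a member of $|-2K_Y|$. This includes every smooth double octic threefold.*

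(2) *Varieties rationally dominated by a product of projective K3 surfaces, elliptic curves, rationally connected manifolds and manifolds as in Theorem 1.*

(3) *Total spaces of fibrations which have a rational section, a chain connected general fibre and a smooth chain connected projective base.*

**Remark 6.** The proofs in [OA] for projective K3 surfaces and in [ADGWX1] for rationally connected manifolds use curves which move in families covering $X$, and whose directions span the tangent space. A chain in Theorem 3 may contain rigid curves, with arbitrarily negative normal bundle. Long discs in such curves have very thin tubular neighbourhoods. Lemmas 1.4 and 4.3 make these curves usable.

Lemmas 2.2, 2.3 and 3.1 adapt three devices of [OA]: extension along spokes and across sectors, propagation across a small disc, and a change of source coordinates which leaves only one long variable. We need them in all dimensions, and the first two in a relative form, so we give full proofs.

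In §1 we introduce a relation between holomorphic maps and show how to concatenate it. In §2 we study it along the fibres of a submersion, and in §3 we use it to construct entire maps. §§4 and 5 contain the algebraic geometry. The theorems are proved in §6.

## §1. Preliminaries

In §§1–3, $X$ is a connected complex manifold with a complete Hermitian metric. We write $\Delta_R=\{|z|<R\}$. The open discs of radius $1/3$ with centres $0$ and $1$ are denoted by $D_0$ and $D_1$. Rectangles in $\mathbf C=\mathbf R^2$ have sides parallel to the axes.

A *Stein compact* is a compact subset of $\mathbf C^m$ with a basis of Stein neighbourhoods. Two compact sets $A,B$ form a *Cartan pair* if $A$, $B$, $A\cap B$, $A\cup B$ are Stein compacts and $A\setminus B$, $B\setminus A$ have disjoint closures. The following is the standard existence and gluing lemma for local sprays [F, §§5.7–5.10].

**Lemma 1.1.** (1) *Let $f$ be a holomorphic map to $X$ defined near a Stein compact $K$. Then there are a ball $W$ centred at $0$ in some $\mathbf C^N$ and a holomorphic map $f^\sharp(x,v)$ to $X$, defined near $K\times\overline W$, which is a submersion in $v$ and satisfies $f^\sharp(x,0)=f(x)$.*

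(2) *Let $(A,B)$ be a Cartan pair, let $A',B'$ be neighbourhoods of $A,B$, and let $W$ be a ball centred at $0$. Let $f:A'\times W\to X$ be holomorphic, and a submersion in $v$ along $(A\cap B)\times\{0\}$. Let $g_\nu:B'\times W\to X$ be holomorphic maps which converge to $f$ uniformly on $C'\times W$, for some neighbourhood $C'$ of $A\cap B$.*

*Then for large $\nu$ there is a holomorphic map to $X$, defined near $A\cup B$, which has the form $f(x,\alpha_\nu(x))$ on $A$ and $g_\nu(x,\beta_\nu(x))$ on $B$. Here $\alpha_\nu$ and $\beta_\nu$ tend uniformly to $0$.*

Note that (2) requires no bound on $g_\nu$ away from $A\cap B$.

**Definition 1.2.** Let $\varphi_0,\varphi_1:P\to X$ be holomorphic maps from a complex manifold. A *bridge* from $\varphi_0$ to $\varphi_1$ is a sequence of holomorphic maps
$$H_\nu:\Delta_\nu\times P\to X\qquad(\nu\ge2)$$
which converges to $\varphi_0$ uniformly on $D_0\times P$ and to $\varphi_1$ uniformly on $D_1\times P$. We write $\varphi_0\sim\varphi_1$ *at* $p\in P$ if a bridge exists over some neighbourhood of $p$.

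The relation is symmetric. It is preserved by composition with holomorphic maps on either side.

We shall often reparametrize a bridge. Let $K_0,K_1\subset\mathbf C$ be disjoint compact sets whose union has connected complement. By Runge's theorem there is a polynomial $q$ with $q(K_j)\subset D_j$ for $j=0,1$. For large $\nu$ the map $H_\nu(q(z),p)$ is defined for $z$ in any prescribed bounded set, and it converges to $\varphi_j(p)$ for $z$ near $K_j$.

**Lemma 1.3.** *If $H:\mathbf C\times P\to X$ is holomorphic, then $H(0,\cdot)\sim H(1,\cdot)$ at every point of $P$.*

*Proof.* Take polynomials $q_\nu$ tending to $0$ on $\overline D_0$ and to $1$ on $\overline D_1$. Then $H(q_\nu(z),p)$ is a bridge over any relatively compact open subset of $P$.

We do not claim that $\sim$ is transitive. The following substitute imposes no condition on the first of the two bridges.

**Lemma 1.4.** *Suppose that $\varphi_0\sim\varphi_1$ at $p_0$. Let $a,b:\Gamma\to X$ be holomorphic maps from a manifold, with $a$ a submersion and $a\sim b$ at $\gamma_0$. Let $\psi:(P,p_0)\to(\Gamma,\gamma_0)$ be a holomorphic germ with $a\psi=\varphi_1$. Then $\varphi_0\sim b\psi$ at $p_0$.*

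*Proof.* Shrinking $\Gamma$, we may assume that $\Gamma=U\times U'$ with $U$ open in $X$, that $a$ is the first projection, and that there is a bridge $H_\nu$ from $a$ to $b$ over $\Gamma$. Then $\psi=(\varphi_1,h)$. Choose a closed coordinate ball $P_0$ about $p_0$ near which both $\psi$ and a bridge from $\varphi_0$ to $\varphi_1$ are defined.

Fix $R>2$ and a small $\varepsilon>0$. Consider the Cartan pair
$$A=\{|z|\le R,\ \operatorname{Re}z\le3/5\}\times P_0,\qquad B=\{|z|\le R,\ \operatorname{Re}z\ge2/5\}\times P_0 .$$
Reparametrizing the first bridge, we obtain a map $f$, holomorphic near $A\cup B$, which is $\varepsilon$-close to $\varphi_0$ on $\overline D_0\times P_0$ and to $\varphi_1$ on $B$. In particular $f(B)\subset U$. Take $f^\sharp$ as in Lemma 1.1(1), with $W$ so small that $f^\sharp(B\times\overline W)\subset U$.

Let $q$ be a polynomial which maps $\{|z|\le R,\ 2/5\le\operatorname{Re}z\le3/5\}$ into $D_0$ and $\overline D_1$ into $D_1$. For $(z,p)$ near $B$ put
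$$g_\nu(z,p,v)=H_\nu\bigl(q(z),\,f^\sharp(z,p,v),\,h(p)\bigr).$$
These maps converge to $f^\sharp$ near $A\cap B$, and to $b(f^\sharp,h)$ over $\overline D_1\times P_0$.

Lemma 1.1(2) gives a holomorphic map near $\overline\Delta_R\times P_0$ which is arbitrarily close to $f$ on $\overline D_0\times P_0$ and to $b(f,h)$ on $\overline D_1\times P_0$. The ball $P_0$ does not depend on $R$ or $\varepsilon$. Letting $R\to\infty$ and $\varepsilon\to0$ proves Lemma 1.4.

## §2. Linked points in the fibres of a submersion

Let $X^\circ\subset X$ be open and let $\pi:X^\circ\to Z^\circ$ be a holomorphic submersion. Denote by $p_1,p_2$ the two projections $X^\circ\times_{Z^\circ}X^\circ\to X$. Both are submersions.

**Definition 2.1.** Two points $x,x'$ of a fibre of $\pi$ are *linked* if $p_1\sim p_2$ at $(x,x')$. An open set $V\subset X^\circ$ is *small* if there is a bridge from $p_1$ to $p_2$ over all of $V\times_{Z^\circ}V$. The bridges may take values anywhere in $X$.

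Being linked is symmetric. It is also transitive. Indeed, suppose that $(x,x')$ and $(x',x'')$ are linked, and let $s$ be a local section of $\pi$ through $x'$. Then $p_1\sim s\pi p_1$ at $(x,x'')$. Lemma 1.4 with $\psi=(s\pi p_1,p_2)$ gives $p_1\sim p_2$ there.

Hence a point which is linked to some point is linked to itself, and has a small neighbourhood.

**Lemma 2.2.** *Let $K=[a_0,a_1]\times[-b,b]\subset K'=[a_0,a_2]\times[-b,b]$ be rectangles, and let $I$ be the right side of $K$. Let $P\subset\mathbf C^k$ be compact and convex. Let $g(\zeta,w)$ be a holomorphic map to $X$, defined near $K\times P$, such that:*

(i) *for each $\zeta\in I$, the set $g(\{\zeta\}\times P)$ lies in a small open set;*

(ii) *near $I\times P$, the map $g$ is a submersion in $w$, and $\pi g$ does not depend on $\zeta$.*

*Then $g$ is a uniform limit on $K\times P$ of maps holomorphic near $K'\times P$.*

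*Proof.* By compactness we can divide $I$ into segments $I_1,\dots,I_l$ so that $g$ maps a convex neighbourhood of $I_j\times P$ into a small open set $V_j$, and satisfies (ii) there. Pick $\zeta_j\in I_j$.

Let $E$ be the union of $K$ and the horizontal segments of $K'$ through the end points of all the $I_j$. The horizontal retraction $E\to K$ is continuous and is holomorphic in the interior of $E$. Also $\mathbf C\setminus E$ is connected. By Mergelyan's theorem we can choose a polynomial $\theta$ as close to this retraction as we wish.

Let $S_j\subset K'$ be the closed rectangle to the right of $I_j$, and let $d(\zeta)$ be the distance from $\zeta$ to $E$. For a small $\delta>0$ and $1\le j\le l$ put
$$A_0=K'\cap\{d\le2\delta\},\qquad A_j=S_j\cap\{d\ge3\delta\},\qquad B_j=S_j\cap\{\delta\le d\le4\delta\}.$$
The sets $A_0,\dots,A_l$ are pairwise disjoint, and so are $B_1,\dots,B_l$. The sets
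$$A=(A_0\cup\dots\cup A_l)\times P,\qquad B=(B_1\cup\dots\cup B_l)\times P$$
form a Cartan pair with union $K'\times P$. If $\delta$ is small, then $\theta(A_0)$ is close to $K$ and $\theta(B_j)$ is close to $I_j$.

For $v$ in a small ball of $\mathbf C^k$ define
$$f(\zeta,w,v)=\begin{cases}g(\theta(\zeta),w+v)&\text{near }A_0\times P,\\ g(\zeta_j,w+v)&\text{near }A_j\times P,\ j\ge1.\end{cases}$$
By (ii) this is a submersion in $v$ along $A\cap B$.

The rectangle $A_j$ and the U-shaped set $A_0\cap S_j$ are disjoint, and their union has connected complement. Choose a polynomial $q_j$ which maps the first into $D_0$ and the second into $D_1$. Let $H^j_\nu$ be a bridge from $p_1$ to $p_2$ over $V_j\times_{Z^\circ}V_j$. Near $B_j\times P$ put
$$g_\nu(\zeta,w,v)=H^j_\nu\bigl(q_j(\zeta),\ g(\zeta_j,w+v),\ g(\theta(\zeta),w+v)\bigr).$$
The last two arguments lie in $V_j$, and by (ii) they have the same image under $\pi$. So $g_\nu$ is defined for large $\nu$, and it converges to $f$ near $A\cap B$.

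Lemma 1.1(2) gives a map holomorphic near $K'\times P$ which is close to $g(\theta(\zeta),w)$, and hence to $g$, on $K\times P$. This proves Lemma 2.2.

**Lemma 2.3.** *Let $F$ be a fibre of $\pi$ and let $x'\in F$. Suppose that all points of $F$ outside a nowhere dense closed analytic subset are linked to $x'$. Then any two points of $F$ are linked.*

*Proof.* We may assume that $\dim F>0$. It is enough to link a given $x\in F$ to $x'$. Take coordinates centred at $x$ in which $\pi$ is a linear projection. Choose a short vector $u$ in its kernel such that $tu$ is linked to $x'$ for $0<|t|\le1$.

The circle $|t|=1$ is compact. So there is a closed ball $P$ about $0$ such that each set $P+tu$ with $|t|=1$ lies in a small open set. Thus
$$g(\zeta,w)=w+e^\zeta u$$
satisfies the hypotheses of Lemma 2.2, with this same $P$, for every rectangle $K$ whose right side lies on $\operatorname{Re}\zeta=0$.

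Given $R>2$ and a small $\varepsilon>0$, take a polynomial $q$ with $|e^q|<\varepsilon$ on $\overline D_0$ and $|q+1|<\varepsilon$ on $\overline D_1$. Choose $K\supset q(\overline D_0\cup\overline D_1)$ and $K'\supset q(\overline\Delta_R)$. Let $G$ be an approximation to $g$ given by Lemma 2.2. Then $G(q(z),w)$ is defined on $\Delta_R\times P$. It is close to $w$ for $z\in D_0$, and close to $\tau(w):=w+e^{-1}u$ for $z\in D_1$. Hence $\mathrm{id}\sim\tau$ at $x$.

It follows that $p_1\sim\tau p_1$ at $(x,x')$. We have $\pi\tau=\pi$, and $\tau(x)$ is linked to $x'$. Lemma 1.4 with $\psi=(\tau p_1,p_2)$ now gives $p_1\sim p_2$ at $(x,x')$. This proves Lemma 2.3.

## §3. Entire maps

In this section $\pi$ is the constant map on $X^\circ=X$.

**Lemma 3.1.** *Suppose that every point of $X$ is linked to itself. Then every holomorphic map to $X$ defined near a product of closed rectangles in $\mathbf C^m$ is a uniform limit there of entire maps. In particular $X$ is strongly dominable.*

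*Proof.* Adding a dummy variable, we may assume that $m\ge2$. It is enough to approximate the map by one defined near a product in which one side of one rectangle has been moved outwards by a prescribed amount. Repeating this step with summable errors gives an entire limit, since the metric is complete.

After a change of coordinates, the rectangle and its enlargement are
$$Q=[-a,0]\times[-b,b],\qquad Q'=[-a,a']\times[-b,b].$$
Apply the Riemann mapping theorem to neighbourhoods of the other rectangles. We may then assume that the given map $f$ is holomorphic near
$$\Omega=\bigl([-a,\delta]\times[-b-\delta,b+\delta]\bigr)\times\overline\Delta_1^{\,m-1}\qquad(\delta>0).$$
We have to approximate it on $Q\times P$ by maps holomorphic near $Q'\times P$, where $P=\overline\Delta_s^{\,m-1}$ and $s<1$.

Take $f^\sharp$ near $\Omega\times\overline W$ as in Lemma 1.1(1). Fix
$$s<s_1<r_0<r<r_1<r_2<1,\qquad P_1=\overline\Delta_{s_1}^{\,m-1}.$$
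Let $N$ be a large integer. Define entire functions of $(z,w)=(z,w_2,\dots,w_m)$ by
$$x_1=re^{z-\delta/2},\qquad x_{j+1}=w_{j+1}+(x_j/r)^N,$$
and put $\Theta(z,w)=(z,x_2,\dots,x_m)$. The sets
$$A=(Q'\times P)\cap\{|x_m|\le r_1\},\qquad B=(Q'\times P)\cap\{|x_m|\ge r\}$$
form a Cartan pair. Indeed, the intersection of a convex open set with the preimage under $x_m$ of an open subset of $\mathbf C$ is Stein.

**Claim (1).** *As $N\to\infty$, the map $\Theta$ tends to the identity uniformly on $Q\times P$. For large $N$ we have $Q\times P\subset A$ and $\Theta(A)\subset\Omega$.*

On $Q\times P$ we have $|x_1/r|\le e^{-\delta/2}$ and $|w_j/r|\le s/r<1$. So $x_j-w_j\to0$ for $j\ge2$, by induction on $j$. On $A$, descending induction gives $|x_j|\le2^{1/N}r<1$ for $j<m$. For $j=1$ this means that $\operatorname{Re}z\le\delta/2+(\log2)/N$. Claim (1) follows.

Next we parametrize $\Theta$ on $B$. Let $\operatorname{Log}$ be the principal branch, and let $M$ bound $|\operatorname{Log}(1-t)|$ for $|t|\le s_1/r_0$. For $\operatorname{Re}\zeta\ge\log r_0$ and $w\in P_1$ put $\zeta_m=\zeta$ and
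$$\zeta_j=\log r+\frac1N\Bigl(\zeta_{j+1}+\operatorname{Log}\bigl(1-w_{j+1}e^{-\zeta_{j+1}}\bigr)\Bigr)\qquad(j=m-1,\dots,1).\tag{3.1.1}$$
For large $N$ we get inductively $\operatorname{Re}\zeta_j\ge\log r+(\log r_0-M)/N>\log r_0$, so these functions are defined. The recursion also gives
$$|\zeta_j(\zeta,w)-\zeta_j(\zeta,0)|\le2M/N,\qquad \operatorname{Im}\zeta_1(\zeta,0)=N^{1-m}\operatorname{Im}\zeta.\tag{3.1.2}$$
If moreover $\operatorname{Re}\zeta\le0$, then $\operatorname{Re}\zeta_j=\log r+O(1/N)$ for $j<m$. Put
$$\Xi(\zeta,w)=(\zeta_1-\log r+\delta/2,\ e^{\zeta_2},\dots,e^{\zeta_m}),$$
$$K=[\log r_0,\log r_2]\times[-b',b'],\qquad b'=N^{m-1}(b+\delta/2).$$
For large $N$ these estimates show that $\Xi(K\times P_1)\subset\Omega$. They also show that $\Xi(\{\zeta\}\times P_1)$ has diameter $O(1/N)$, uniformly in $\zeta\in K$.

**Claim (2).** *For large $N$ there is a holomorphic function $\xi$ near $B$ such that $e^\xi=x_m$, $|\operatorname{Im}\xi|<b'$ and $\Theta(z,w)=\Xi(\xi(z,w),w)$.*

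On $B$, descending induction gives $|x_j|\ge r(r_0-s)^{1/N}>r_0$ for $j<m$. So we may define
$$\xi_1=\log r+z-\delta/2,\qquad \xi_{j+1}=N(\xi_j-\log r)-\operatorname{Log}(1-w_{j+1}/x_{j+1}).$$
Then $e^{\xi_j}=x_j$, and the $\xi_j$ satisfy (3.1.1). Take $\xi=\xi_m$. By (3.1.2) we have $|\operatorname{Im}\xi|\le N^{m-1}(b+2M/N)<b'$ on $B$. This proves Claim (2).

The small open sets cover $X$. Hence there is $\lambda>0$ such that every set of diameter less than $\lambda$ which meets $f(\Omega)$ lies in a small open set. Shrink $W$, and then take $N$ large. By uniform continuity of $f^\sharp$, the map
$$g(\zeta,(w,v))=f^\sharp(\Xi(\zeta,w),v)$$
satisfies the hypotheses of Lemma 2.2 with parameter set $P_1\times\overline W$.

Extend $K$ to the right to a rectangle $K'$ which contains $\xi(B)$ in its interior. Lemma 2.2 gives maps $G_\nu$, holomorphic near $K'\times P_1\times\overline W$, which converge to $g$ over $K$. The set $\xi(A\cap B)$ lies in the interior of $K$. So by Claim (2) the maps $G_\nu(\xi(z,w),w,v)$, defined near $B$, converge near $A\cap B$ to $f^\sharp(\Theta(z,w),v)$.

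Lemma 1.1(2) gives a map holomorphic near $Q'\times P$ and arbitrarily close to $f\Theta$ on $A$. By Claim (1) this is the required approximation.

Finally, let $x\in X$ and apply the result to the inverse of a chart centred at $x$. By the Cauchy estimates and the inverse function theorem, a close entire approximation takes the value $x$ at a point where its differential is invertible. This proves Lemma 3.1.

## §4. Chain connected varieties

By a *modification* of a smooth variety we mean a composite of blowing-ups with smooth centres.

**Lemma 4.1.** *Let $X'\to X$ be a modification of a smooth variety.*

(1) *Every morphism from a smooth curve to $X$, over any algebraically closed extension of $\mathbf C$, lifts to $X'$.*

(2) *If $X$ is chain connected, so is $X'$.*

*Proof.* It is enough to treat one blowing-up. A curve which is not mapped into the centre lifts by properness. For a curve mapped into the centre, choose a line subbundle of the pull-back of the normal bundle. This gives (1). Since the fibres of the blowing-up are projective spaces, (2) follows from (1).

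A *correspondence* on an irreducible variety $Z$ will mean an irreducible closed subvariety of $Z\times Z$ which dominates both factors. Let $\Gamma,\Gamma'$ be correspondences, and let $\Lambda$ be an irreducible component of $\Gamma\times_Z\Gamma'$ which dominates $Z$. By generic flatness $\Lambda$ dominates $\Gamma$ and $\Gamma'$. The closure of its image under the two outer projections is called a *composite* of $\Gamma$ and $\Gamma'$.

A dominant rational map $\rho:Z\dashrightarrow Z'$ with irreducible general fibres defines a correspondence $\Gamma_\rho$. Its general point is a pair of general points of a general fibre. The next lemma is a form of the usual quotient construction (compare [Ko, IV.4.13]).

**Lemma 4.2.** *Let $\mathcal G$ be a set of correspondences on $Z$ which is closed under transposition and composites. Suppose that it has a member of dimension greater than $\dim Z$. Then $\Gamma_\rho\in\mathcal G$ for some dominant rational map $\rho:Z\dashrightarrow Z'$ with irreducible general fibres and $\dim Z'<\dim Z$.*

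*Proof.* We use points with coordinates in a universal domain over $\mathbf C$. Suppose that $(a,b)$ and $(b,c)$ are generic points of members of $\mathcal G$, and that $a$ and $c$ are algebraically independent over $\mathbf C(b)$. Then $(a,c)$ is a generic point of a composite, hence of a member of $\mathcal G$.

Take $\Gamma\in\mathcal G$ of maximal dimension $\dim Z+k$, so that $k\ge1$. Let $(a,b)$ be a generic point of $\Gamma$. Let $F\subset Z$ be the locus of $b$ over $\overline{\mathbf C(a)}$. It is geometrically irreducible of dimension $k$.

**Claim (1).** *$\alpha F=F$ for every automorphism $\alpha$ of the universal domain over $\mathbf C(b)$.*

Suppose first that $a'=\alpha a$ is independent of $a$ over $\mathbf C(b)$. Let $b'$ be a generic point of $\alpha F$ over $\overline{\mathbf C(a,b,a')}$. Then $(a,a')$ is a generic point of a member of $\mathcal G$. Also $(a',b')$ is a generic point of $\Gamma$, and $b'$ is independent of $a$ over $\mathbf C(a')$. So $(a,b')$ is a generic point of a member of $\mathcal G$.

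By maximality, the locus of $b'$ over $\overline{\mathbf C(a)}$ has dimension at most $k$. It contains $\alpha F$, so it equals $\alpha F$. Thus $\alpha F$ is defined over $\overline{\mathbf C(a)}$. Since it contains $b$, it contains $F$, and hence equals $F$.

For arbitrary $\alpha$, choose an automorphism $\beta$ over $\mathbf C(b)$ with $\beta a$ independent of $(a,\alpha a)$ over $\mathbf C(b)$. Applying the first case twice gives $F=\beta F=\alpha F$. This proves Claim (1).

By Claim (1), the field of definition $L\supset\mathbf C$ of $F$ is contained in $\mathbf C(b)=\mathbf C(Z)$. The point $b$ is generic on $F$ over $L$. So $L$ is algebraically closed in $\mathbf C(Z)$, and $\mathbf C(Z)/L$ has transcendence degree $k$. Let $\rho$ be the map defined by this extension.

If $b''$ is generic on $F$ over $\overline{\mathbf C(a,b)}$, then $(b,b'')$ is a generic point of $\Gamma_\rho$. It is also a generic point of a composite of the transpose of $\Gamma$ with $\Gamma$. This proves Lemma 4.2.

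Now let $X$ be smooth and quasi-projective. Let $\pi:X\to Z$ be a dominant morphism with irreducible general fibres.

We say that $\pi$ is *linked* if there is a dense smooth Zariski open set $Z^\circ\subset Z$ such that $\pi$ is smooth and surjective over $Z^\circ$, and any two points of a fibre over $Z^\circ$ are linked.

A *horizontal family* for $\pi$ is a morphism $c:G\to X$ of the following kind. The variety $G$ is a group scheme over a smooth irreducible variety $T$, and is either $T\times\mathbf C^*$ or a family of elliptic curves. The map $\pi c$ is dominant, and is not constant on a general fibre of $G\to T$. We do *not* require $c$ to be dominant.

Let $\Gamma(c)$ be the closure of the image of $G\times_TG$ in $Z\times Z$. It is a correspondence of dimension greater than $\dim Z$. Let $\mathcal G(c)$ be the smallest set of correspondences which contains $\Gamma(c)$ and is closed under transposition and composites.

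**Lemma 4.3.** *Suppose that $\pi$ is linked, and let $c$ be a horizontal family for $\pi$. Let $\rho:Z\dashrightarrow Z'$ be given by Lemma 4.2 for $\mathcal G(c)$. If $\pi'=\rho\pi$ extends to a morphism $X\to Z'$, then $\pi'$ is linked.*

*Proof.* For a correspondence $\Gamma$, consider dense Zariski open subsets $\Gamma^\circ\subset\Gamma\cap(Z^\circ\times Z^\circ)$ which are smooth over both factors. The set
$$X_{\Gamma^\circ}=\{(x,x')\in X\times X:(\pi x,\pi x')\in\Gamma^\circ\}$$
is a manifold, and its projections $p_1,p_2$ to $X$ are submersions. Call $\Gamma$ *good* if, for some such $\Gamma^\circ$, we have $p_1\sim p_2$ at every point of $X_{\Gamma^\circ}$. The transpose of a good correspondence is good.

**Claim (1).** *$\Gamma(c)$ is good.*

Let $a,b:G\times_TG\to X$ be the two projections followed by $c$. Locally on $G\times_TG$, the difference of the two projections is $\exp\eta$ for a holomorphic section $\eta$ of the Lie algebra bundle. Translating the first projection by $\exp(z\eta)$, $z\in\mathbf C$, and using Lemma 1.3, we see that $a\sim b$ at every point.

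By generic smoothness we can choose $\Gamma^\circ$ so that $G\times_TG\to\Gamma(c)$ has a local holomorphic section near every point of $\Gamma^\circ$. Let $(x,x')\in X_{\Gamma^\circ}$. Composing such a section with $a$ and $b$, we obtain germs $\varphi_0,\varphi_1$ on $X_{\Gamma^\circ}$ at $(x,x')$ with
$$\varphi_0\sim\varphi_1,\qquad\pi\varphi_0=\pi p_1,\qquad\pi\varphi_1=\pi p_2 .$$
The points $\varphi_1(x,x')$ and $x'$ lie in one fibre over $Z^\circ$, so they are linked. Lemma 1.4 with $\psi=(\varphi_1,p_2)$ gives $\varphi_0\sim p_2$. By symmetry $p_2\sim\varphi_0$. A second application, with $\psi=(\varphi_0,p_1)$, gives $p_2\sim p_1$. This proves Claim (1).

**Claim (2).** *A composite $\Gamma_3$ of good correspondences $\Gamma_1,\Gamma_2$ is good.*

Let $\Lambda\subset\Gamma_1\times_Z\Gamma_2$ be the component defining $\Gamma_3$. Choose $\Gamma_3^\circ$ so that near each of its points $\Lambda\to\Gamma_3$ has a local holomorphic section with values in $\Gamma_1^\circ\times_Z\Gamma_2^\circ$. Lift the middle point to $X$ by a local section of $\pi$.

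Near any point of $X_{\Gamma_3^\circ}$ this gives a holomorphic map $\varphi$ to $X$ such that $(p_1,\varphi)$ takes values in $X_{\Gamma_1^\circ}$ and $(\varphi,p_2)$ takes values in $X_{\Gamma_2^\circ}$. Then $p_1\sim\varphi$, and Lemma 1.4 gives $p_1\sim p_2$. This proves Claim (2).

By the two claims $\Gamma_\rho$ is good. Let $Z_1\subset Z^\circ$ be a dense open set on which $\rho$ is a smooth morphism. We may take $\Gamma_\rho^\circ$ open in $Z_1\times_{Z'}Z_1$. Then $X_{\Gamma_\rho^\circ}$ is a Zariski open subset of $X\times_{Z'}X$ which dominates $Z'$, and its points are linked for $\pi'$.

Over a dense smooth open subset of $Z'$, the map $\pi'$ is smooth, each fibre $F$ is irreducible, and $F\times F$ meets $X_{\Gamma_\rho^\circ}$. So some $x'\in F$ is linked to all points of a dense Zariski open subset of $F$. By Lemma 2.3 any two points of $F$ are linked. This proves Lemma 4.3.

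## §5. Double coverings of rationally connected manifolds

Let $\pi:X\to Y$ be a double covering as in Theorem 4. For $Y=\mathbf P^n$ and $\deg B=2n+2$, it is classical that lines with $n-1$ points of tangency to $B$ give elliptic curves covering $X$ (see [V]). For general $Y$ we produce the tangencies by Mori's bend-and-break. As in the proofs by Campana and by Kollár, Miyaoka and Mori that Fano manifolds are rationally connected (see [Ko, Chapter V]), we look for a curve which leaves a fibre of a quotient map.

**Lemma 5.1.** *Let $\Sigma\subset Y$ be a non-empty proper closed subvariety. Suppose that $\Sigma$ has a Euclidean neighbourhood $U$ such that every irreducible complete curve in $U$ which meets $\Sigma$ lies in $\Sigma$. Then $X$ contains an irreducible complete curve of geometric genus at most $1$ which meets $\pi^{-1}(\Sigma)$ and is not contained in it.*

*Proof.* Suppose that there is no such curve. Fix an ample divisor $H$ on $Y$. Since $Y$ is rationally connected, some morphism $g:\mathbf P^1\to Y$ has an image which meets $\Sigma$ and is not contained in it. Let $\mathcal H$ be the set of such morphisms of minimal $H$-degree. Each member of $\mathcal H$ is birational onto its image.

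No $g\in\mathcal H$ has image in $B$, for it would then lift to $X$. Let $a(g)$ be the number of points of odd multiplicity in $g^*B$. The normalization of $\mathbf P^1\times_YX$ is a double covering of $\mathbf P^1$ branched at exactly these points. If $a(g)\le4$, its components have genus at most $1$, contrary to our assumption. Hence $a(g)\ge6$.

Choose $g\in\mathcal H$ with $a=a(g)$ minimal. We may assume that $y=g(\infty)$ lies in $\Sigma$. Put $d=\deg g^*B$.

**Claim (1).** *The map $g$ lies in an irreducible one-parameter family of maps $g_t$ with $g_t(\infty)=y$ and $a(g_t)\le a$, whose images sweep out a surface.*

The scheme of morphisms $\mathbf P^1\to Y$ sending $\infty$ to $y$ has dimension at least $-\deg g^*K_Y$ at $g$ [Ko, II.1]. This number is at least $d/2$, because $-(2K_Y+B)$ is nef.

Near $g$, the rule $g'\mapsto g'^*B$ is a morphism to the space $\mathbf P^d$ of effective divisors of degree $d$. The divisors $E+2E'$, with $E,E'$ effective and $\deg E=a$, form a closed subvariety of codimension $(d-a)/2$. Its preimage therefore has dimension at least
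$$d/2-(d-a)/2=a/2\ge3$$
at $g$. The reparametrizations of $g$ which send $\infty$ to $y$ form a set of dimension $2$. Claim (1) follows.

Let $T$ be the smooth completion of the normalized parameter curve. Resolve the rational map $\mathbf P^1\times T\dashrightarrow Y$ to a morphism $f:S\to Y$ from a smooth surface. The proper transform $S_\infty$ of $\{\infty\}\times T$ is a section of $S\to T$, and $f(S_\infty)=y$. A general $g_t$ belongs to $\mathcal H$.

**Claim (2).** *We may assume that $S\to T$ is a $\mathbf P^1$-bundle, and that the restriction of $f$ to every fibre belongs to $\mathcal H$.*

The image of any fibre is connected and contains $y$. It is not contained in $\Sigma$. Otherwise the images of nearby general fibres would lie in $U$, and hence in $\Sigma$. So some component of the fibre has an image which meets $\Sigma$ and is not contained in it.

By minimality of the degree, this component has multiplicity one and $f$ contracts all the other components. A reducible fibre of a ruling contains a $(-1)$-curve different from any given component of multiplicity one. So we can blow down the other components one by one, and $f$ descends. This proves Claim (2).

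By Claim (2), $f^*B$ contains no fibre. Write $f^*B=D+2D'$ with $D$ reduced and $D'$ effective. The degree of $D$ over $T$ equals $a(g_t)$ for general $t$. It is therefore $a$, by Claim (1) and the minimality of $a$.

If $D$ cut out a non-reduced divisor on some fibre, that fibre would give a member of $\mathcal H$ with fewer than $a$ points of odd multiplicity. Hence $D\to T$ is étale. After an étale base change, $D$ consists of $a\ge6$ disjoint sections. A $\mathbf P^1$-bundle with three disjoint sections is trivial. So $S$ has no curve of negative self-intersection.

On the other hand, $f^*H$ is nef and big, and $f^*H\cdot S_\infty=0$. The Hodge index theorem gives $S_\infty^2<0$. This contradiction proves Lemma 5.1.

## §6. Proofs of Theorems 1, 3 and 4 and Corollary 5

We begin with Theorem 3. Put $X_0=X$, and let $\pi_0:X_0\to Z_0$ be the inclusion in a projective closure. Suppose that we have constructed a modification $X_i$ of $X$ and a dominant morphism $\pi_i:X_i\to Z_i$ with irreducible general fibres, where $Z_i$ is projective and $\dim Z_i>0$.

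By Lemma 4.1, $X_i$ is chain connected. A chain from a very general point to a point of another fibre has a first member which leaves the initial fibre. So a very general fibre of $\pi_i$ meets a non-hyperbolic curve which $\pi_i$ does not contract.

The morphisms from $\mathbf C^*$ and from elliptic curves to $X_i$ belong to countably many algebraic families with smooth irreducible bases. Since $\mathbf C$ is uncountable, one of these is a horizontal family $c_i$ for $\pi_i$.

Apply Lemma 4.2 to $\mathcal G(c_i)$. We get $\rho_i:Z_i\dashrightarrow Z_{i+1}$, with $Z_{i+1}$ projective of smaller dimension. By Hironaka's theorem there is a modification $X_{i+1}\to X_i$ on which $\pi_{i+1}=\rho_i\pi_i$ is a morphism. Its general fibres are irreducible. The construction stops at a modification $X'=X_k$ for which $Z_k$ is a point.

From now on we regard all the $\pi_i$ as morphisms on $X'$. Apply Lemma 4.1(1) to the geometric generic member of $c_i$. It shows that $c_i$ lifts to $X'$ after a dominant generically finite base change. This does not alter $\Gamma(c_i)$.

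The morphism $\pi_0:X'\to Z_0$ is birational, so it is linked. By Lemma 4.3 and induction, every $\pi_i$ is linked. For $i=k$ this says that any two points of $X'$ are linked for the constant map.

Compose the bridges with $X'\to X$. We see that any two points of the open subset of $X$ over which this map is an isomorphism are linked in $X$. By Lemma 2.3, any two points of $X$ are linked. Now Lemma 3.1 gives assertion (1), and [ADGWX1, Theorem 1.4] gives assertion (2). This proves Theorem 3.

Next we prove Theorem 4. Let $\pi:X\to Y$ be the covering and $\sigma$ its involution. Call two points of $X$ equivalent if they are equal or are joined by a chain of complete curves of geometric genus at most $1$. Such curves form countably many families, and every component of a limit of them again has geometric genus at most $1$.

Campana's quotient theorem for normal projective varieties ([C, Theorem 1.1]; see also [Ko, IV.4]) therefore applies. It gives a dense Zariski open set $X^\circ\subset X$ and a proper surjective morphism $r:X^\circ\to Z^\circ$ whose very general fibres are equivalence classes.

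Suppose that $\dim Z^\circ>0$. For a very general $x\in X$, the fibres through $x$ and $\sigma x$ are both equivalence classes. So they have the form $F$ and $\sigma F$. Put $\Sigma=\pi(F)$. Then $\Sigma\ne Y$ and $\pi^{-1}(\Sigma)=F\cup\sigma F$.

Choose a Stein neighbourhood $V$ of $\{r(x),r(\sigma x)\}$ in $Z^\circ$, and put
$$U=Y\setminus\pi\bigl(X\setminus r^{-1}(V)\bigr).$$
This is a neighbourhood of $\Sigma$. Let $C\subset U$ be an irreducible complete curve which meets $\Sigma$. Each component of $\pi^{-1}(C)$ meets $F\cup\sigma F$, and is contracted by $r$ since $V$ is Stein. Hence $C\subset\Sigma$.

Lemma 5.1 now gives a curve of geometric genus at most $1$ which meets $F\cup\sigma F$ and is not contained in it. This is impossible, since $F$ and $\sigma F$ are equivalence classes. So $Z^\circ$ is a point, which proves (1).

If $X$ is klt, then the fibres of a projective resolution $\widetilde X\to X$ are rationally chain connected, and the resolution has a rational section over every curve in $X$ [HM, Corollaries 1.5 and 1.7]. Hence chains in $X$ lift to chains in $\widetilde X$. Together with Theorem 3 this gives (2), and proves Theorem 4.

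We now prove Theorem 1. The fixed locus is a divisor, so $Y=X/\sigma$ is smooth. The ramification formula gives $2K_Y+B\equiv0$, where $B\ne0$ is the branch divisor. Thus $K_Y$ is not pseudo-effective, and $Y$ is uniruled [BDPP].

Let $Z$ be a smooth projective model of the maximal rationally connected quotient of $Y$, and put $k=\dim Z<n$. Suppose that $k>0$. Then $Z$ is not uniruled [GHS], so $K_Z$ is pseudo-effective [BDPP]. Pulling back $k$-forms, we obtain a subsheaf of $\Omega_X^k$ of rank one and non-negative degree.

But $\Omega^k_X$ is Hermite–Einstein of degree zero, with irreducible holonomy representation. So it is stable [Kb, Chapter V]. Its rank is greater than one, and we reach a contradiction.

Thus $Y$ is rationally connected, and $X$ is chain connected by Theorem 4. A smooth projective variety birational to $X$ is the image of a modification of $X$, so it is chain connected by Lemma 4.1. Theorem 1 now follows from Theorem 3.

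Finally we prove Corollary 5. By Theorem 3 only chain connectedness has to be checked. Assertion (1) follows from Theorem 4, because Fano manifolds are rationally connected.

A projective K3 surface is covered by curves of geometric genus at most $1$, and has an ample divisor whose components are rational [MM, Appendix]. So it is chain connected. Chain connectedness passes to products. By Lemma 4.1 it also passes to dominant rational images of smooth projective varieties. This gives (2).

In a chain connected projective variety *any* two points are joined by a chain, as one sees by specializing chains. In (3), resolve the rational section by a modification of the base. Its image is chain connected by Lemma 4.1, and a very general point of the total space is joined to this image inside its fibre. This proves (3), and completes the proof of Corollary 5.

## References

[ADGWX1] S. An, Y.-H. Du, B. Guo, P.-C. Wang and S.-Y. Xie, Local characterizations of Oka manifolds, arXiv:2610.10475.

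[ADGWX2] S. An, Y.-H. Du, B. Guo, P.-C. Wang and S.-Y. Xie, Oka manifolds are ubiquitous, arXiv:2610.10493.

[BDPP] S. Boucksom, J.-P. Demailly, M. Păun and T. Peternell, The pseudo-effective cone of a compact Kähler manifold and varieties of negative Kodaira dimension, *J. Algebraic Geom.* **22** (2013), 201–248.

[BL] G. Buzzard and S. Lu, Algebraic surfaces holomorphically dominable by $\mathbf C^2$, *Invent. Math.* **139** (2000), 617–659.

[C] F. Campana, Orbifolds, special varieties and classification theory: an appendix, *Ann. Inst. Fourier* **54** (2004), 631–665.

[F] F. Forstnerič, *Stein Manifolds and Holomorphic Mappings*, 2nd ed., Springer, 2017.

[GHS] T. Graber, J. Harris and J. Starr, Families of rationally connected varieties, *J. Amer. Math. Soc.* **16** (2003), 57–67.

[HM] C. Hacon and J. McKernan, On Shokurov's rational connectedness conjecture, *Duke Math. J.* **138** (2007), 119–136.

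[Kb] S. Kobayashi, *Differential Geometry of Complex Vector Bundles*, Princeton Univ. Press, 1987.

[Ko] J. Kollár, *Rational Curves on Algebraic Varieties*, Springer, 1996.

[MM] S. Mori and S. Mukai, The uniruledness of the moduli space of curves of genus 11, in: *Lecture Notes in Mathematics* **1016** (1983), 334–353.

[OA] OpenAI, Every complex K3 surface is Oka, preprint, September 2026, github.com/openai/math.

[V] C. Voisin, On some problems of Kobayashi and Lang; algebraic approaches, in: *Current Developments in Mathematics 2003*, Int. Press, 53–125.

[XZ] S.-Y. Xie and S. Zhao, Periods of Oka K3 surfaces are dense, arXiv:2608.24392.

[Z] D.-Q. Zhang, Quotients of K3 surfaces modulo involutions, *Japan. J. Math.* **24** (1998), 335–366.
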